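\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,mathrsfs,fullpage,hyperref}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{egs}[equation]{Examples}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}_t}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\Spc}{\mathscr{S}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Dg}{\mathsf{D}^{\mathrm{gr}}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Var}{\mathrm{Var}}
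\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Cof}{\mathrm{Cof}}
\newcommand{\Tors}{\mathrm{Tors}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\gmap}{\mathrm{map}^{\mathrm{gr}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator*{\colim}{colim}

\title{An algebraic model for rational equivariant spectra and their change of groups functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Williamson identified the algebraic counterparts of induction, restriction and coinduction for (co)free rational spectra over connected compact Lie groups. We remove both the (co)freeness and the connectedness hypotheses. For any compact Lie group $G$ we define an abelian category of injective dimension at most twice the rank of $G$, using the cohomology of Weyl groups and Euler classes, and we show that its differential graded objects model all rational $G$-spectra. This proves the existence part of a conjecture of Greenlees. In these models induction and coinduction become explicit exact functors, and restriction becomes derived coextension of scalars. The proof lifts the weights of mixed Hodge theory to rational $G$-spectra.
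\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Equivariant arguments seldom stay with a single group, so an algebraic model for equivariant spectra should describe the passage between groups as well as each category separately. In the first part of this paper we construct an abelian category for each compact Lie group, together with functors relating the categories of different groups. In the second part we show that these model rational equivariant spectra and their change of groups functors.

\subsection{Algebraic models for rational $G$-spectra}
A conjecture of Greenlees~\cite{Gr06} asks, for every compact Lie group $G$, for an abelian category whose differential graded (dg) objects are Quillen equivalent to rational $G$-spectra. Such categories are known for finite groups~\cite{Ba09}, for $SO(2)$, $O(2)$ and $SO(3)$~\cite{Sh02,Ba17,Ke17}, for tori~\cite{GS18}, and for the subgroups of $SU(3)$ and $Sp(2)$; see~\cite{Gr26}, where the general case is recorded as a conjecture. For general $G$ there are models once the geometric isotropy is restricted. These include free spectra~\cite{GS11,GS14}, cofree spectra~\cite{PW}, toral spectra~\cite{BGK} and blocks with finite Weyl groups~\cite{Gr25}. Balchin--Barthel--Greenlees~\cite{BBG} filter the whole category so that the layers are algebraic, but do not construct an abelian model for it.

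Write $W_GK=N_GK/K$ for the Weyl group of a subgroup $K$, and $W^e_GK$ for its identity component. An object $M$ of our category $\A(G)$ has a \emph{stalk} $M_K$ at each subgroup $K$, which is a torsion $H^*BW^e_GK$-module with a compatible action of $\pi_0W_GK$. It also has a structure map, built using Euler classes, which relates $M_K$ to the stalks at the subgroups of $K$; see Definition~\ref{defn:A}. The closest earlier construction is the torsion model of Greenlees for a torus~\cite{Gr99,Gr21}. He shows that it has injective dimension at most twice the rank and that it supports an Adams spectral sequence. We take our notation and our choice of homology theory from his work.

\subsection{Change of groups}
Let $i\colon H\to G$ be the inclusion of a subgroup. Following~\cite{Wi}, we write $i_*\dashv i^*\dashv i_!$ for induction, restriction and coinduction, and $\theta_*\dashv\theta^*\dashv\theta_!$ for extension, restriction and coextension of scalars along a ring map $\theta$. For free spectra, the algebraic counterparts of the first triple were described on homotopy categories by Greenlees--Shipley~\cite{GS11} for connected groups and by Greenlees~\cite{Gr15} in general. The subgroups of the circle are treated at the same level in~\cite{Gr99}. Williamson~\cite[Theorem 1.1]{Wi} proved a correspondence of Quillen functors, assuming that the spectra are free or cofree and that $G$ and $H$ are connected. His models are built for one inclusion at a time, and they consist of torsion or complete modules in the abelian sense when the ranks agree.

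We treat all rational spectra and all inclusions at once. For $K\le H$ let $\theta\colon H^*BW^e_GK\to H^*BW^e_HK$ be the restriction map. In Section~\ref{sec:functors} we construct three functors.
\begin{itemize}
\item An exact functor $\Ind\colon\A(H)\to\A(G)$ with stalks
\[(\Ind N)_K=\bigoplus_{K'}\Q[\pi_0W_GK']\otimes_{\Q[\pi_0W_HK']}\theta^*N_{K'},\]
where $K'$ runs over the $H$-conjugacy classes of subgroups of $H$ which are $G$-conjugate to $K$.
\item Its right adjoint $\Res\colon\A(G)\to\A(H)$, with stalks $(\Res M)_K=\theta_!M_K$.
\item For each representation $V$ of $H$, an exact self-equivalence $\Sigma^V$ of $\A(H)$ with stalks $(\Sigma^VN)_K=\widetilde H_*(S^{V^K})\otimes N_K$. We write $\Sigma^{-V}$ for its inverse.
\end{itemize}
Let $\Sp_G$ denote the $\infty$-category of rational $G$-spectra, and $\D\A(G)$ the $\infty$-category of dg objects in $\A(G)$ with the quasi-isomorphisms inverted.

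\begin{thm}\label{thm:main}
For every compact Lie group $G$, the abelian category $\A(G)$ has injective dimension at most $2\rk G$, and there is an equivalence $\Theta_G\colon\Sp_G\to\D\A(G)$. The stalk of $H_*\Theta_GX$ at $K$ is the Borel $W_G^eK$-homology of the geometric fixed points $\Phi^KX$. For every inclusion $i\colon H\to G$ of compact Lie groups, the vertical functors in the diagram
\[
\begin{tikzcd}[column sep=10em,row sep=5em]
\Sp_G \arrow[r,"\Theta_G","\simeq"'] \arrow[d,"i^*" description] & \D\A(G) \arrow[d,"\R\!\Res" description]\\
\Sp_H \arrow[r,"\Theta_H"',"\simeq"] \arrow[u,xshift=-6mm,"i_*" description] \arrow[u,xshift=6mm,"i_!" description] & \D\A(H) \arrow[u,xshift=-12mm,"\Ind" description] \arrow[u,xshift=14mm,"\Ind\Sigma^{-\tau}" description]
\end{tikzcd}
\]
correspond, where $\tau=\mathfrak g/\mathfrak h$ is the tangent representation. Moreover, the $\Theta_G$ form a natural equivalence of functors on the category of compact Lie groups and injective homomorphisms, acting by $i^*$ and $\R\!\Res$.
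\end{thm}

\begin{rem}
In Appendix~\ref{sec:appendix} we realize $\Theta_G$ by a zig-zag of Quillen equivalences $\Sp_G\simeq_Q d\A(G)$, along which the Quillen pairs $(i_*,i^*)$ and $(\Ind,\Res)$ correspond. In particular, Greenlees' conjecture holds in the form stated in~\cite[\S1.1]{Wi} and~\cite[\S1]{Gr26}.
\end{rem}

\begin{rem}
A finer form of the conjecture asks for injective dimension exactly $\rk G$; see~\cite{BBG}. We do not prove this. It concerns models of standard type, whereas ours is of torsion type. We also make no claim about monoidal structures, and we do not compare $\Theta_G$ with the equivalences previously constructed in special cases.
\end{rem}

The part of Theorem~\ref{thm:main} lying over the trivial subgroup is as follows. Let $\Tors(G)$ be the category of torsion modules over the twisted group ring $H^*BG_e[\pi_0G]$, where $G_e$ is the identity component. Here $\Sigma^\tau$ is the tensor product with $\widetilde H_*(S^\tau)$.

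\begin{thm}\label{thm:free}
There are equivalences between free rational $G$-spectra and $\D\Tors(G)$, one for each compact Lie group $G$, such that for every inclusion $i\colon H\to G$ the functors $i_*$, $i^*$ and $i_!$ correspond respectively to
\[\Q[\pi_0G]\otimes_{\Q[\pi_0H]}\theta^*\Sigma^\tau(-),\qquad \Sigma^{-\tau}\R\theta_!(-)\qquad\text{and}\qquad \Q[\pi_0G]\otimes_{\Q[\pi_0H]}\theta^*(-).\]
The same holds for cofree spectra.
\end{thm}

For connected groups these are the functors $\Sigma^a\theta^*$, $\Sigma^{-a}\R\theta_!$ and $\theta^*$ of~\cite{Wi}, where $a=\dim G/H$. They now act on the abelian models whatever the ranks.

\subsection{Summary of the method}
The Borel homology of the geometric fixed points defines a homology theory $h$ with values in a semisimple category. By Brown representability it has a right adjoint $I$. We calculate the comonad $hI$, and $\A(G)$ is its category of coalgebras. Every $G$-spectrum is finitely built from the spectra $IP$. It therefore suffices to show that the dg category they span is formal, naturally in $G$.

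For this we use that orbits and unit spheres of representations are equivariantly homotopy equivalent to complex varieties. Together with a theorem of Cirici--Horel~\cite{CH}, this gives a lift of $\Sp_G$ in which mapping objects are graded by weight. We show that the spectra $IP$ have lifts whose mapping objects are pure.

That purity forces formality is an idea going back to~\cite{DGMS}, and we use it in the monoidal form of~\cite{CH}. Graded lifts of this kind are familiar for categories of sheaves~\cite{BGS,HL}. The relation between injective objects, comonads and Adams resolutions is developed in general in~\cite{PP}.

\subsection{Conventions}
Spectra and (co)homology are rational throughout. Subgroups are closed, and representations are orthogonal and finite dimensional. Vector spaces and modules are graded, and $\Hom$ denotes graded maps. We write $\D$ for the derived $\infty$-category of $\Q$, and $\Spc$ and $\Spc_G$ for the $\infty$-categories of spaces and $G$-spaces. Large dg categories are regarded as small in a larger universe.

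\part{The algebraic setup}

\section{Background}
This section collects the facts about groups, modules and spectra which we need.

\subsection{Subgroups}
We call $(L,K)$ a \emph{connected pair} if $K$ is a normal subgroup of $L$ and $L/K$ is connected. For $K\le G$ we write $\widetilde K_G$ for the preimage of $W_G^eK$ in $N_GK$, so that $(\widetilde K_G,K)$ is a connected pair.

\begin{lem}\label{lem:groups}\leavevmode
\begin{enumerate}
\item If $(L,K)$ is a connected pair, there is a connected subgroup $C\le L$ which centralizes $K$ and is a finite cover of $L/K$.
\item A compact Lie group $K$ has finitely many conjugacy classes of subgroups $J$ with $\rk J=\rk K$, and $W_KJ$ is finite for each of them.
\item For $H,K\le G$ and an $H$-space $A$ we have
\[(G\times_HA)^K\cong\coprod_{K'}W_GK'\times_{W_HK'}A^{K'},\]
where $K'$ runs over the finitely many $H$-conjugacy classes of subgroups of $H$ which are $G$-conjugate to $K$.
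\end{enumerate}
\end{lem}
\begin{proof}
For (1), the group $K$ acts trivially on $\mathfrak l/\mathfrak k$, so $\mathfrak l^K\to\mathfrak l/\mathfrak k$ is onto. Hence the identity component of the centralizer of $K$ maps onto $L/K$. A surjection of connected compact Lie groups splits after passing to a finite cover of the target, and this gives $C$.

For (2), we may assume that $J$ contains a fixed maximal torus $S$ of $K$. Then $J_e$ is determined by a set of roots, and $J=J_eN_JS$ with $N_JS/S$ a subgroup of the finite group $N_KS/S$. This leaves finitely many possibilities. The group $C$ for the pair $(\widetilde J_K,J)$ is connected and centralizes $S$. So it lies in $S\le J$, and $W^e_KJ$ is trivial.

For (3), if $K\le H$ then the tangent space $(\mathfrak g/\mathfrak h)^K$ of $(G/H)^K$ at $eH$ is a quotient of $\mathfrak g^K$. Applying this at every point shows that the $W_GK$-orbits in the compact manifold $(G/H)^K$ are open. They are classified by the $H$-conjugacy class of $K'=g^{-1}Kg$ for $gH$ in the orbit. The formula follows by projecting $(G\times_HA)^K$ to $(G/H)^K$.
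\end{proof}

\subsection{Flat and injective modules}
Let $\Gamma$ be a connected compact Lie group. The ring $R=H^*B\Gamma$ is polynomial on $\rk\Gamma$ generators of even degree. We write $\m$ for its augmentation ideal. A module is \emph{torsion} if each element is killed by a power of $\m$, and its \emph{socle} is the submodule killed by $\m$. The module $H_*B\Gamma$ is torsion and injective, with socle $\Q$. For a connected subgroup $\Gamma'$, the $R$-module $H^*B\Gamma'$ is finitely generated by Venkov's theorem.

\begin{lem}\label{lem:modules}
Let $Q$ be a vector space and $\Gamma'\le\Gamma$ a connected subgroup.
\begin{enumerate}
\item The $R$-module $\Hom(H_*B\Gamma,Q)$ is flat.
\item The map $H^*B\Gamma'\otimes_R\Hom(H_*B\Gamma,Q)\to\Hom(H_*B\Gamma',Q)$ is an isomorphism.
\item The map $H_*B\Gamma\otimes Q\to H_*B\Gamma\otimes_R\Hom(H_*B\Gamma,Q)$ induced by the augmentation $H_*B\Gamma\to\Q$ is an isomorphism.
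\item If $F$ is flat, then $H_*B\Gamma\otimes_RF$ is torsion and injective.
\end{enumerate}
\end{lem}
\begin{proof}
Statements (1) and (2) hold for $Q=\Q$, and any $Q$ is a retract of a product of shifts of $\Q$. They follow in general because, over a Noetherian ring, products of flat modules are flat and tensoring with a finitely generated module preserves products.

By (2) with $\Gamma'=1$, the map of flat modules $R\otimes Q\to\Hom(H_*B\Gamma,Q)$ is an isomorphism modulo $\m$. It is therefore an isomorphism after tensoring with any module of finite length, and hence with any torsion module. This proves (3).

For (4), write $F$ as a filtered colimit of finitely generated free modules. Filtered colimits of injective modules are injective since $R$ is Noetherian.
\end{proof}

\subsection{Equivariant spectra}\label{sec:spectra}
Write $\Loc(\Gamma)=\mathrm{Fun}(B\Gamma,\D)$. For a real vector space $V$ let $o(V)=\widetilde H_*(S^V)$, a line in degree $\dim V$. If $\Gamma$ is connected and acts on $V$, there is a unique homotopy class of equivalences $S^V\simeq o(V)$ in $\Loc(\Gamma)$ inducing the identity on homology, where $o(V)$ has the trivial action. This is the \emph{Thom equivalence}. By uniqueness it is compatible with direct sums, restriction and conjugation. The inclusion $S^0\to S^V$ then gives the \emph{Euler class} $e(V)\in H^*B\Gamma\otimes o(V)$.

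We use the following standard facts. For the first three see~\cite{LMS,MM}, and for the last see~\cite[Corollary C.7]{GM}.
\begin{itemize}
\item The functors $\Phi^K\colon\Sp_G\to\Loc(W_GK)$ are symmetric monoidal, preserve colimits, extend the fixed points of $G$-spaces, commute with restriction and are jointly conservative.
\item If $K$ is normal in $L$, then $\Phi^KX\simeq\colim_V(S^V\wedge X)^K$ for $X\in\Sp_L$. Here $V$ runs over the subrepresentations of a complete $L$-universe with $V^K=0$.
\item There is a natural Wirthm\"uller equivalence $i_!Y\simeq i_*(S^{-\tau}\wedge Y)$.
\item As a presentably symmetric monoidal $\infty$-category, $\Sp_G$ is obtained from $\Spc_G\otimes\D$ by universally inverting the representation spheres.
\end{itemize}

\section{The abelian category}\label{sec:category}
In this section we define $\A(G)$. A sheaf of vector spaces on a topological space is the same thing as a family of stalks with a coaction of the Godement comonad $(TP)_x=\colim_{U\ni x}\prod_{y\in U}P_y$. Our definition has the same shape, with representations in place of neighbourhoods.

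\subsection{Systems}
\begin{defn}
A \emph{$G$-system} $P$ consists of a vector space $P_K$ for each $K\le G$ and isomorphisms $c_g\colon P_K\to P_{gKg^{-1}}$ for $g\in G$. We require that $c_gc_{g'}=c_{gg'}$, and that $c_g$ is the identity of $P_K$ when $g\in\widetilde K_G$. We write $\V(G)$ for the category of $G$-systems.
\end{defn}

The category $\V(G)$ is the product over conjugacy classes of the categories of $\Q[\pi_0W_GK]$-modules, so it is semisimple. The restriction $P\mapsto P|_H$ has an exact left adjoint given by
\[(\ind P)_K=\bigoplus_{K'}\Q[\pi_0W_GK']\otimes_{\Q[\pi_0W_HK']}P_{K'},\]
with $K'$ as in Lemma~\ref{lem:groups}(3). We often omit restrictions from the notation. A representation $V$ of $G$ gives a self-equivalence $\Sigma^V$ of $\V(G)$, where $(\Sigma^VP)_K=o(V^K)\otimes P_K$.

Let $(L,K)$ be a connected pair in $G$ and let $\Gamma=L/K$. Let $E(L,K)$ be the $L$-system whose value at $J$ is $H_*BW_L^eJ$ if $J\le K$ and zero otherwise. We set
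\[F_{L,K}(P)=\Hom_{\V(L)}(E(L,K),P).\]
So an element $f$ is an $L$-equivariant family of linear maps $f_J\colon H_*BW^e_LJ\to P_J$ for $J\le K$. The homomorphisms $W^e_LJ\to\Gamma$ make $F_{L,K}(P)$ an $H^*B\Gamma$-module. If $(L',K')$ is a connected pair with $L'\le L$ and $K'\le K$, the inclusions $W^e_{L'}J\le W^e_LJ$ give a restriction map $F_{L,K}(P)\to F_{L',K'}(P)$.

\begin{lem}\label{lem:F}
The $H^*B\Gamma$-module $F_{L,K}(P)$ is flat. If $K\le L'\le L$ and $\Gamma'=L'/K$ is connected, then restriction gives an isomorphism $H^*B\Gamma'\otimes_{H^*B\Gamma}F_{L,K}(P)\cong F_{L',K}(P)$.
\end{lem}
\begin{proof}
Choose $C$ as in Lemma~\ref{lem:groups}(1), so that $L=KC$ and $K\cap C$ is finite. For $J\le K$ we have $N_LJ=(N_KJ)C$, so $W^e_KJ\times C\to W^e_LJ$ is a finite cover. Hence $H_*BW^e_LJ\cong H_*BW^e_KJ\otimes H_*B\Gamma$. Since $C\le\widetilde J_L$ for every $J\le K$, a family is $L$-equivariant if and only if it is $K$-equivariant. We obtain an isomorphism of $H^*B\Gamma$-modules
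\[F_{L,K}(P)\cong\Hom(H_*B\Gamma,F_{K,K}(P)).\]
It is compatible with restriction if for $L'$ we use the identity component of $C\cap L'$. Now apply Lemma~\ref{lem:modules}(1) and (2).
\end{proof}

Consider the representations $V$ of $L$ with $V^K=0$, and the homotopy classes of equivariant isometric embeddings between them. This category is filtered, because any two embeddings $V\to V'$ become homotopic in $V'\oplus V$. We define
\[\cO_{L,K}(P)=\colim_{V^K=0}F_{L,K}(\Sigma^VP),\]
where an embedding $V\to V\oplus U$ multiplies $f_J$ by the Euler class $e(U^J)\in H^*BW^e_LJ\otimes o(U^J)$.

Any representation of $L'$ without $K$-fixed vectors embeds in a representation of $L$, and it lands in the orthogonal complement of the $K$-fixed subspace. So the representations restricted from $L$ are cofinal in the colimit defining $\cO_{L',K}(P)$. By Lemma~\ref{lem:F}, the module $\cO_{L,K}(P)$ is flat and
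\begin{equation}\label{eq:basechange}
H^*B\Gamma'\otimes_{H^*B\Gamma}\cO_{L,K}(P)\cong\cO_{L',K}(P).
\end{equation}

\subsection{The comonad}
For a $G$-system $P$ we define $TP=T_GP$ by
\[(TP)_K=H_*BW^e_GK\otimes_{H^*BW^e_GK}\cO_{\widetilde K_G,K}(P),\]
with $c_g$ given by transport of structure. We need four natural maps. To describe them at $K$, write $L=\widetilde K_G$ and $\Gamma=W^e_GK$, and take $x\in H_*B\Gamma$ and $f\in F_{L,K}(\Sigma^VP)$.
\begin{enumerate}
\item \emph{The counit} $\eps\colon TP\to P$ is given by $\eps(x\otimes f)=f_K(x)$.
\item \emph{Change of groups} $\lambda\colon T_H(P|_H)\to(T_GP)|_H$. For $K\le H$ let $\Gamma'=W^e_HK$. By~\eqref{eq:basechange} we have $(T_HP)_K=H_*B\Gamma'\otimes_{H^*B\Gamma}\cO_{L,K}(P)$, and $\lambda$ is induced by $H_*B\Gamma'\to H_*B\Gamma$.
\item \emph{Suspension} $\sigma\colon T\Sigma^UP\to\Sigma^UTP$, for a representation $U$ of $G$. Write $U=U^K\oplus U'$ as a representation of $L$. Then $\sigma$ is the isomorphism induced by
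\[F_{L,K}(\Sigma^V\Sigma^UP)\cong o(U^K)\otimes F_{L,K}(\Sigma^{V\oplus U'}P).\]
\item \emph{The comultiplication} $\delta\colon TP\to TTP$. For $J\le K$, restrict $f$ to $f|_J\in F_{\widetilde J_L,J}(\Sigma^VP)$. This group is the term of $\cO_{\widetilde J_L,J}(\Sigma^VP)$ indexed by the zero representation. The \emph{germ} of $f$ at $J$ is the composite
\[\gamma(f)_J\colon H_*BW^e_LJ\xrightarrow{-\otimes f|_J}(T_L\Sigma^VP)_J\xrightarrow{\ \sigma\ }(\Sigma^VT_LP)_J\xrightarrow{\ \lambda\ }(\Sigma^VT_GP)_J.\]
The germs form an element $\gamma(f)\in F_{L,K}(\Sigma^VTP)$, and we set $\delta(x\otimes f)=x\otimes\gamma(f)$.
\end{enumerate}

\begin{prop}\label{prop:comonad}
These formulas define a comonad $(T,\eps,\delta)$ on $\V(G)$. If $(B,\beta)$ is either $((-)|_H,\lambda)$ or $(\Sigma^U,\sigma)$, then
\[B\eps\circ\beta=\eps\qquad\text{and}\qquad B\delta\circ\beta=\beta\circ T\beta\circ\delta.\]
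\end{prop}

We prove this in Section~\ref{sec:realize} by identifying $T$ with the comonad of an adjunction. That argument uses none of the intervening material.

\begin{defn}\label{defn:A}
The \emph{torsion model} $\A(G)$ is the category of $T$-coalgebras. So an object is a $G$-system $M$ with a map $\rho\colon M\to TM$ such that $\eps\rho=1$ and $\delta\rho=(T\rho)\rho$. We write $\Cof(G)$ for the full graded subcategory of objects isomorphic to a cofree coalgebra $TP$.
\end{defn}

The functor $T$ is additive and commutes with shifts. It is exact because $\V(G)$ is semisimple. So $\A(G)$ is a graded abelian category, and the forgetful functor to $\V(G)$ creates colimits and finite limits. Since $\Hom_{\A(G)}(M,TP)=\Hom_{\V(G)}(M,P)$, cofree coalgebras are injective.

Every object $M$ is the kernel of $\delta-T\rho\colon TM\to TTM$, and this map is $H^*BW^e_GK$-linear at $K$. Therefore $M_K$ is naturally a torsion $H^*BW^e_GK$-module, and the maps $c_g$ are semilinear. For $M=TP$ this is the evident module structure.

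\begin{egs}
If $G$ is finite, then $T$ is the identity and $\A(G)=\V(G)$. If $G=SO(2)$, then $(TP)_{C_n}=H_*B(G/C_n)\otimes P_{C_n}$ and
\[(TP)_G=P_G\times\mathcal E^{-1}\prod_n\Hom(H_*B(G/C_n),P_{C_n}),\]
where $\mathcal E^{-1}$ inverts the Euler classes. If $G=O(2)$, then $(TP)_G=P_G\times\big(\prod_nQ_n/\bigoplus_nQ_n\big)$, where $Q_n$ is the space of Weyl group invariants in $P_{D_{2n}}$.
\end{egs}

\section{Resolutions and change of groups}
In this section we bound the injective dimension of $\A(G)$, describe its derived category, and construct the functors which appear in Theorem~\ref{thm:main}.

\subsection{Injective dimension}
\begin{lem}\label{lem:socle}
Suppose that $P_J=0$ whenever $\rk J<\rk K$. Then $\eps$ maps the socle of $(TP)_K$ isomorphically onto $P_K$.
\end{lem}
\begin{proof}
Let $L=\widetilde K_G$ and $\Gamma=L/K$. By Lemma~\ref{lem:groups}(2), only finitely many conjugacy classes of subgroups $J\le K$ contribute to $F_{L,K}(\Sigma^VP)$. So $(TP)_K$ is a finite sum with one term for each of them. By Lemma~\ref{lem:modules}(3) the term for $J=K$ is $H_*B\Gamma\otimes P_K$, whose socle is $P_K$.

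Suppose that $J\ne K$. Then $W_KJ$ is finite, so $H^*BW^e_LJ=H^*B\Gamma$. By the Peter--Weyl theorem some nontrivial irreducible representation of $K$ has a nonzero $J$-fixed vector. Hence there is a representation $U$ of $L$ with $U^K=0$ and $U^J\neq0$. Adding $U$ to $V$ multiplies the factor for $J$ by an element of $\m$. Every element of $H_*B\Gamma$ is killed by a power of $\m$, so the term for $J$ vanishes in the colimit.
\end{proof}

\begin{thm}\label{thm:dimension}
Let $r=\rk G$. Every $M\in\A(G)$ has a resolution
\[0\to M\to TP^0\to\cdots\to TP^{2r}\to0.\]
\end{thm}
\begin{proof}
By Lemma~\ref{lem:modules}(4), the stalks of cofree coalgebras are injective modules. Each ring $H^*BW^e_GK$ has global dimension at most $r$. So if we embed in a cofree coalgebra and pass to the cokernel $r$ times, we reach an object all of whose stalks are injective.

Now suppose that $N$ has injective stalks and vanishes at all subgroups of rank less than $k$. Let $P\subseteq N$ be the system of socles. Choose a retraction $N\to P$ in $\V(G)$, and let $u\colon N\to TP$ be the corresponding map of coalgebras. Each $u_K$ is injective on the socle, and hence injective because $N_K$ is torsion. As $N_K$ is injective, $u_K$ splits. So the cokernel of $u$ has injective stalks.

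If $\rk K\le k$, then $u_K$ is an isomorphism on socles by Lemma~\ref{lem:socle}. A complement to its image is then torsion with zero socle, so it is zero. Thus the cokernel of $u$ vanishes at all subgroups of rank less than $k+1$. Performing this step for $k=0,\dots,r$ completes the resolution.
\end{proof}

\subsection{The derived category}
Let $d\A(G)$ be the dg category of objects of $\A(G)$ equipped with a differential of degree $-1$. It has shifts and cones, and $\D\A(G)$ is its quotient by the acyclic objects. We regard $\Cof(G)$ as a full dg subcategory, with all differentials zero.

We recall from~\cite{BK} that a dg category has a \emph{pretriangulated hull}, obtained by adjoining shifts and cones. The construction is functorial and preserves quasi-equivalences. Suppose that every object of a pretriangulated dg category is \emph{finitely built}, by shifts and cones, from a full subcategory. Then it is naturally quasi-equivalent to the hull of that subcategory.

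\begin{prop}\label{prop:derived}
The category $\D\A(G)$ is the pretriangulated hull of $\Cof(G)$.
\end{prop}
\begin{proof}
Let $\mathcal K\subseteq d\A(G)$ consist of the objects finitely built from $\Cof(G)$. Since $TP$ is injective, we have $H_*\Hom(M,TP)=\Hom(H_*M,TP)$. So $\Hom(M,N)$ is acyclic whenever $M$ is acyclic and $N\in\mathcal K$. It remains to find a quasi-isomorphism from any $M$ to an object of $\mathcal K$.

We use induction on the number of terms in a cofree resolution of $H_*M$, which we may take to be finite by Theorem~\ref{thm:dimension}. The case $H_*M=0$ is clear. Otherwise lift $H_*M\to TP^0$ to a chain map $M\to TP^0$. Its cone has homology $TP^0/H_*M$, so by induction it has a quasi-isomorphism to some $N\in\mathcal K$. Then $M$ maps quasi-isomorphically to the fibre of $TP^0\to N$.
\end{proof}

\subsection{The functors}\label{sec:functors}
Let $H\le G$ and $N\in\A(H)$. We give $\ind N$ the structure map adjoint to
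\[N\xrightarrow{\ \rho\ }T_HN\longrightarrow T_H((\ind N)|_H)\xrightarrow{\ \lambda\ }(T_G\ind N)|_H.\]
The two identities in Proposition~\ref{prop:comonad} give the two coalgebra axioms. We obtain an exact functor $\Ind\colon\A(H)\to\A(G)$. The displayed maps are $H^*BW^e_GK$-linear at $K$, so the stalks of $\Ind N$ are the modules described in the introduction.

Similarly, for $M\in\A(G)$ the map $\sigma^{-1}\circ\Sigma^U\rho$ makes $\Sigma^UM$ a coalgebra. This defines an exact self-equivalence $\Sigma^U$ of $\A(G)$, and $\sigma\colon T\Sigma^UP\to\Sigma^UTP$ is an isomorphism of coalgebras.

For a map of systems $g\colon TP\to P'$, write $\hat g\colon TP\to TP'$ for the corresponding map of coalgebras. Under $\sigma$, the functor $\Sigma^U$ sends $\hat g$ to $(\Sigma^Ug\circ\sigma)^\wedge$.

\begin{prop}\label{prop:res}
The functor $\Ind$ has a right adjoint $\Res$. It sends $T_GP$ to $T_H(P|_H)$ and $\hat g$ to $(g|_H\circ\lambda)^\wedge$, and its stalks are $(\Res M)_K\cong\theta_!M_K$.
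\end{prop}
\begin{proof}
We have $\Hom(\Ind N,T_GP)=\Hom_{\V(H)}(N,P|_H)=\Hom(N,T_H(P|_H))$. This bijection sends $\phi\colon N\to T_H(P|_H)$ to the map adjoint to $\lambda\phi$, which gives the formulas on $\Cof(G)$. Every object is a kernel of a map in $\Cof(G)$, so the right adjoint exists everywhere.

Write $R=H^*BW^e_GK$ and $R'=H^*BW^e_HK$. The counit gives a natural $R$-linear map $(\Res M)_K\to M_K$, and so a map $(\Res M)_K\to\Hom_R(R',M_K)$. For $M=TP$ and $\cO=\cO_{\widetilde K_G,K}(P)$ this is the canonical map
\[\Hom_R(R',H_*BW^e_GK)\otimes_R\cO\to\Hom_R(R',H_*BW^e_GK\otimes_R\cO).\]
It is an isomorphism because $\cO$ is flat and $R'$ is finitely presented. Both sides are left exact in $M$, so the general case follows.
\end{proof}

Since $\Ind$ is exact, we get a derived adjunction $\Ind\dashv\R\!\Res$. Under Proposition~\ref{prop:derived}, the functors $\R\!\Res$ and $\Sigma^U$ are the extensions to pretriangulated hulls of their restrictions to $\Cof(G)$.

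\part{The comparison with topology}

\section{The homology theory}
In this section we show that $T$ is the comonad associated to a homology theory, and deduce that every $G$-spectrum has a finite Adams resolution.

\subsection{Injective spectra}
For $X\in\Sp_G$ we define a $G$-system $hX=h^GX$ by
\[(hX)_K=\pi_*\big((\Phi^KX)_{hW^e_GK}\big).\]
The Thom equivalences give natural isomorphisms $t\colon h(S^U\wedge X)\cong\Sigma^UhX$. The inclusions $W^e_HK\le W^e_GK$ give natural maps $\kappa\colon h^H(i^*X)\to(h^GX)|_H$.

\begin{lem}\label{lem:conservative}
If $(hX)_K=0$ then $\Phi^KX\simeq0$. In particular, $h$ detects equivalences.
\end{lem}
\begin{proof}
Let $\Gamma$ be connected and let $Z\in\Loc(\Gamma)$ satisfy $Z_{h\Gamma}\simeq0$. The Postnikov tower shows that the free object $C_*\Gamma$ is finitely built from the trivial object $\Q$. Hence the underlying complex $(Z\otimes C_*\Gamma)_{h\Gamma}$ of $Z$ vanishes.
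\end{proof}

As $\V(G)$ is semisimple, Brown representability gives spectra $IP=I_GP$ with
\[[X,IP]^G_*=\Hom_{\V(G)}(hX,P).\]
So $I$ is right adjoint to $h$ on the homotopy category. We write $\cI_G\subseteq\Sp_G$ for the full subcategory of objects equivalent to some $IP$.

\begin{lem}\label{lem:induction}
The map $\ind h^HY\to h^G(i_*Y)$ induced by $\kappa$ and the unit $Y\to i^*i_*Y$ is an isomorphism. The maps $i^*I_GP\to I_H(P|_H)$ and $S^U\wedge IP\to I\Sigma^UP$ induced by $\kappa$ and $t$ are equivalences.
\end{lem}
\begin{proof}
The first map is a map of homology theories in $Y$, so it suffices to treat suspension spectra of $H$-spaces. For compact Lie groups $W'\le W$ and a $W'$-space $A$, Borel homology satisfies
\[H^{W_e}_*(W\times_{W'}A)=H_*^{W'}(\pi_0W\times A)=\Q[\pi_0W]\otimes_{\Q[\pi_0W']}H_*^{W'_e}(A).\]
So the first claim follows from Lemma~\ref{lem:groups}(3). The other two maps are obtained from this isomorphism and from $t$ by passing to right adjoints.
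\end{proof}

\subsection{Realizing the comonad}\label{sec:realize}
Let $(L,K)$ be a connected pair in $G$ and $\Gamma=L/K$. The fixed points $(E\Gamma)^J$ are contractible for $J\le K$ and empty otherwise, so $h^L(E\Gamma_+)=E(L,K)$. Lemma~\ref{lem:induction} therefore gives
\begin{equation}\label{eq:F}
[E\Gamma_+,S^V\wedge IP]^L_*=F_{L,K}(\Sigma^VP).
\end{equation}
The structure of Section~\ref{sec:category} has the following meaning on the left hand side. Restriction to $(L',K')$ is precomposition with the $L'$-map $E(L'/K')\to E\Gamma$. Multiplication by Euler classes is induced by the inclusions of representation spheres. The ring $H^*B\Gamma=[E\Gamma_+,E\Gamma_+]_*^\Gamma$ acts by precomposition. Indeed, for $J\le K$ the functor $\Phi^J$ takes an inflated map to its pullback along $W_LJ\to\Gamma$.

Now take $L=\widetilde K_G$ and $V^K=0$. A map $f$ in~\eqref{eq:F} induces $f_*\colon H_*B\Gamma\to(hIP)_K$. By the above, the formula $\mu(x\otimes f)=f_*x$ gives a well defined map $\mu\colon(TP)_K\to(hIP)_K$. It is natural in $P$ and commutes with conjugation.

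\begin{thm}\label{thm:realize}
The map $\mu\colon TP\to hIP$ is an isomorphism. It identifies $\lambda$ with $\kappa$ and $\sigma$ with $t$. It identifies $\eps$ and $\delta$ with the counit and comultiplication of the comonad $hI$.
\end{thm}
\begin{proof}
Let $Z_V=(S^V\wedge IP)^K$, viewed in $\Loc(\Gamma)$. Then $\pi_*Z_V^{h\Gamma}=F_{L,K}(\Sigma^VP)$ and $\pi_*Z_V=F_{K,K}(\Sigma^VP)$. Since $\Phi^KIP=\colim_VZ_V$, the map $\mu$ at $K$ is the colimit of the evaluation maps
\begin{equation}\label{eq:pairing}
H_*B\Gamma\otimes_{H^*B\Gamma}\pi_*Z_V^{h\Gamma}\to\pi_*(Z_V)_{h\Gamma}.
\end{equation}
By Lemma~\ref{lem:F} with $L'=K$, the map $\pi_*Z_V^{h\Gamma}\to\pi_*Z_V$ is onto. Lifting a basis gives an equivalence $Q\to Z_V$, where $Q=\pi_*Z_V$ has the trivial action. For $Q$, the map~\eqref{eq:pairing} is left inverse to the isomorphism of Lemma~\ref{lem:modules}(3). Hence $\mu$ is an isomorphism.

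We now consider the four maps in turn. The counit $hIP\to P$ sends $f_*x$ to $f_K(x)$, by the definition of~\eqref{eq:F}. So it agrees with $\eps$.

For $K\le H$, the space $(T_HP)_K$ is spanned by the elements $y\otimes f'$, where $y\in H_*BW^e_HK$ and $f'$ is the restriction of some $f\in F_{L,K}(\Sigma^VP)$. Naturality of homotopy orbits gives $\kappa(f'_*y)=f_*\bar y$, where $\bar y$ is the image of $y$ in $H_*B\Gamma$. So $\kappa$ agrees with $\lambda$.

Next let $U=U^K\oplus U'$ and $f\colon E\Gamma_+\to S^V\wedge S^U\wedge IP$. The isomorphism defining $\sigma$ removes the factor $S^{U^K}$ from the target of $f$, using the Thom equivalence of $U^K$ in $\Loc(\Gamma)$. Indeed, this pulls back to the Thom equivalence of $U^K$ over each $W^e_LJ$ with $J\le K$. The map $t$ at $K$ is defined by the same equivalence, so $t$ agrees with $\sigma$.

Finally, the comultiplication of $hI$ is $h\eta$, where $\eta\colon IP\to IhIP=ITP$ is the unit. It sends $f_*x$ to $g_*x$, where $g=(S^V\wedge\eta)\circ f$. Under~\eqref{eq:F}, the component $g_J$ is the composite
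\[H_*BW^e_LJ\xrightarrow{\ f_*\ }h^L(S^V\wedge IP)_J\xrightarrow{\ t\ }(\Sigma^Vh^LIP)_J\xrightarrow{\ \kappa\ }(\Sigma^Vh^GIP)_J.\]
The $\widetilde J_L$-map $EW^e_LJ\to E\Gamma$ induces the identity of $H_*BW^e_LJ$ at $J$. Hence the first arrow sends $y$ to $\mu(y\otimes f|_J)$. The other two arrows are $\sigma$ and $\lambda$, so $g=\gamma(f)$ as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comonad}]
By Theorem~\ref{thm:realize} the formulas describe the comonad $hI$. In particular they are well defined and satisfy the comonad axioms.

The identity $\eps|_H\circ\lambda=\eps$ restates the definition of the equivalence $i^*I_GP\simeq I_H(P|_H)$. Under these equivalences, $i^*$ takes the map $IP\to IP'$ adjoint to $g\colon TP\to P'$ to the map adjoint to $g|_H\circ\lambda$, by naturality of $\kappa$. In particular $i^*\eta$ is adjoint to $\lambda$, so $h(i^*\eta)=T\lambda\circ\delta$. Naturality of $\kappa$ with respect to $\eta$ now gives $\delta|_H\circ\lambda=\lambda\circ T\lambda\circ\delta$. The same argument applies to $\sigma$, with $S^U\wedge-$ and $t$ in place of $i^*$ and $\kappa$.
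\end{proof}

The unit $X\to IhX$ makes $hX$ a coalgebra, so $h$ lifts to a homology theory with values in $\A(G)$. It satisfies
\begin{equation}\label{eq:adams}
[X,IP]^G_*=\Hom_{\A(G)}(hX,TP).
\end{equation}

\begin{cor}\label{cor:injectives}\leavevmode
\begin{enumerate}
\item The functor $h$ is an equivalence from the graded homotopy category $\pi_*\cI_G$ to $\Cof(G)$. It carries $i^*$ to $\Res$ and $S^U\wedge-$ to $\Sigma^U$.
\item Every rational $G$-spectrum is finitely built from $\cI_G$.
\end{enumerate}
\end{cor}
\begin{proof}
The equivalence in (1) is~\eqref{eq:adams}. The effect of $i^*$ and $S^U\wedge-$ on maps was found in the previous proof, and it agrees with the formulas of Section~\ref{sec:functors}.

For (2), choose a finite cofree resolution of $hX$ by Theorem~\ref{thm:dimension}. By~\eqref{eq:adams}, its first map is realized by a map $X\to IP^0$. The cofibre has homology $TP^0/hX$, which has a shorter resolution. We conclude by induction, using Lemma~\ref{lem:conservative} when $hX=0$.
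\end{proof}

\section{Weights}
In this section we construct a lift of $\Sp_G$ which is graded by weight, and use it to put weights on the homology theory $h$.

\subsection{Weights on chains}
Let $\Dg$ be the $\infty$-category of $\mathbb Z$-graded objects in $\D$, with the convolution tensor product. We call the new grading the \emph{weight}, and write $X\tw n$ for $X$ with its weights raised by $n$. The direct sum over all weights is a symmetric monoidal functor $\tot\colon\Dg\to\D$. A vector space graded by degree and weight is \emph{pure} if its part of degree $n$ has weight $n$ for every $n$. An object of $\Dg$ is pure if its homology is.

Let $\Var$ be the category of reduced separated schemes of finite type over $\C$, with the cartesian product.

\begin{thm}[Deligne~\cite{De}, Cirici--Horel~\cite{CH}]\label{thm:CH}
There is a symmetric monoidal functor $w\colon\Var\to\Dg$ and a symmetric monoidal equivalence $\tot wX\simeq C_*(X(\C))$. The part of $H_*(wX)$ of weight $n$ is dual to $\gr^W_nH^*(X)$.
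\end{thm}

Indeed, \cite[\S\S5--6]{CH} lifts singular chains to a symmetric monoidal $\infty$-functor with values in complexes of mixed Hodge structures. In \cite[\S\S3--4]{CH} the weight filtration of mixed Hodge structures is split over $\Q$, naturally and monoidally. We fix such a splitting and reverse the sign of the weights.

\subsection{Equivariant varieties}
Let $\E$ be the $\infty$-category of presheaves of spaces on $\Var$, with the cartesian product. Complex points and $w$ extend to symmetric monoidal left adjoints $b\colon\E\to\Spc$ and $w\colon\E\to\Dg$, and $\tot\circ w\simeq C_*\circ b$. The tensor products of categories below are formed in presentable $\infty$-categories~\cite[\S4.8]{HA}.

Let $G_\C$ be the complexification of $G$, and let $\Var_G$ be the category of varieties with a $G_\C$-action. Write $O_K=G_\C/K_\C$. By Mostow's decomposition~\cite{Mo}, the space $O_K(\C)$ is a $G$-vector bundle over $G/K$. So $G/K\to O_K(\C)$ is a $G$-homotopy equivalence.

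We define $\E_G$ to be the $\infty$-category of presheaves on the full subcategory of $\Var_G$ spanned by the products $S\times O_K$, where $S$ has trivial action. There are fixed point functors
\[(-)^K\colon\E_G\to\E,\qquad X^K(S)=X(S\times O_K).\]
They preserve limits and colimits, and they are jointly conservative. A $G_\C$-variety $X$ defines an object of $\E_G$. In this case $X^K$ is the reduced fixed locus of $K_\C$, whose space of complex points is $X(\C)^K$.

Restriction of presheaves exhibits $\E_G$ as a localization of the presheaves on $\Var_G$. This localization preserves products, and it inverts exactly the maps which are equivalences on all fixed points. Restriction along a homomorphism and passage to complex points are product-preserving functors on $\Var_G$ which commute with fixed points. Their colimit-preserving extensions therefore descend to $\E_G$. In this way $G\mapsto\E_G$ becomes a functor to presentably symmetric monoidal $\infty$-categories under $\E$, with a natural map $b_G\colon\E_G\to\Spc_G$ satisfying $(b_GX)^K\simeq b(X^K)$.

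\begin{lem}\label{lem:elmendorf}
The functor $\E_G\otimes_\E\Spc\to\Spc_G$ induced by $b_G$ is an equivalence.
\end{lem}
\begin{proof}
The functor $(-)^K$ is right adjoint to $-\times O_K\colon\E\to\E_G$. It preserves colimits and satisfies $(S\times X)^K=S\times X^K$ for $S\in\E$. So this is an adjunction of presentable $\E$-modules, and it remains an adjunction after base change along $b$. Consequently, on $\E_G\otimes_\E\Spc$ the functor $\mathrm{Map}(O_K,-)$ preserves all colimits, and evaluation at the identity coset gives $\mathrm{Map}(O_K,O_J)\simeq O_J(\C)^K$.

Since $O_K(\C)\simeq G/K$, the same two statements hold for the objects $O_K(\C)$ of $\Spc_G$. So our functor is fully faithful on the objects $O_K$. These generate the source under colimits, and their images generate the target. As mapping out of them preserves colimits on both sides, the functor is an equivalence.
\end{proof}

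Let $\mathscr N_G=\E_G\otimes_\E\Dg$. Lemma~\ref{lem:elmendorf} and Theorem~\ref{thm:CH} give natural equivalences
\begin{equation}\label{eq:naive}
\mathscr N_G\otimes_{\Dg}\D\simeq(\E_G\otimes_\E\Spc)\otimes\D\simeq\Spc_G\otimes\D.
\end{equation}
We write $\upsilon$ for any functor given by base change along $\tot$. The functors $(-)^K$ induce symmetric monoidal functors $\Phi^K\colon\mathscr N_G\to\Dg$.

\subsection{Graded spectra}
\begin{lem}\label{lem:spheres}
For each representation $V$ of $G$ there is an object $\bS^V\in\mathscr N_G$ with $\upsilon\bS^V\simeq S^V$ and $\Phi^K\bS^V\simeq\Sigma^n\Q\tw n$, where $n=\dim V^K$. These objects are preserved by restriction.
\end{lem}
\begin{proof}
Let $Q(V)\subseteq V\otimes\C$ be the affine quadric $v\cdot v=1$, and let $C_V$ be the cofibre of $Q(V)\to *$ in $\mathscr N_G$. The quadric deformation retracts equivariantly onto the unit sphere of $V$, so $\upsilon C_V\simeq S^V$.

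We have $Q(V)^K=Q(V^K)$. For $n\ge2$ this is the complement of one smooth projective quadric in another. Both have only even cohomology, so by the Gysin sequence the weight of $H^{n-1}Q(V^K)$ is whichever of $n-1$ and $n$ is even. Thus $\Phi^KC_V\simeq\Sigma^n\Q\tw{2\lfloor n/2\rfloor}$, and this also holds for $n=0,1$.

The involution $v\mapsto-v$ splits $C_V$ into eigenspaces $C_V^+\oplus C_V^-$. It acts on $\Phi^KC_V$ by $(-1)^n$. So $\bS^V=C_V^+\oplus C_V^-\tw1$ has the required properties.
\end{proof}

\begin{defn}
Let $\Sp_G^\gr$ be the presentably symmetric monoidal $\infty$-category obtained from $\mathscr N_G$ by universally inverting the objects $\bS^V$, as in~\cite[\S2.1]{Ro}.
\end{defn}

By its universal property, inversion is functorial and commutes with base change. So $\Sp^\gr_G$ is functorial in $G$, and~\eqref{eq:naive} together with Section~\ref{sec:spectra} gives a natural equivalence
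\[\Sp_G^\gr\otimes_{\Dg}\D\simeq\Sp_G.\]
For $X,Y\in\Sp_G^\gr$ we write $\gmap(X,Y)\in\Dg$ for the mapping object. Its part of weight $n$ is $\map(X\tw n,Y)$.

\begin{lem}\label{lem:degrading}
The functor $\upsilon\colon\Sp_G^\gr\to\Sp_G$ is conservative. The objects $O_K\tw n$ are compact generators of $\Sp^\gr_G$, and $\tot\gmap(O_K,Y)\to\map(G/K_+,\upsilon Y)$ is an equivalence for all $Y$.
\end{lem}
\begin{proof}
The functor $\tot$ identifies $\D$ with the modules in $\Dg$ over the Laurent algebra $\bigoplus_n\Q\tw n$. So $\upsilon$ is the free module functor for this algebra, and
\[\map(\upsilon X,\upsilon Y)\simeq\map\Big(X,\bigoplus_nY\tw n\Big).\]
In particular $\map(X,Y)$ is a natural retract of $\map(\upsilon X,\upsilon Y)$. It follows that $\upsilon$ is conservative, and that $O_K$ is compact because $G/K_+$ is. The displayed formula then gives the last claim. The objects $O_K\tw n$ generate because the orbits generate $\Sp_G$ and $\upsilon$ is conservative.
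\end{proof}

\subsection{Weights on the homology theory}
Let $\Gamma$ be a connected subgroup of $W_GK$. Let $\E^\Gamma$ be the cartesian monoidal $\infty$-category of objects of $\E$ with an action of $\Gamma_\C$, and put $\Loc^\gr(\Gamma)=\E^\Gamma\otimes_\E\Dg$. By~\cite[Theorem 4.8.4.6]{HA}, this is the category of modules over the algebra $w\Gamma_\C$ in $\Dg$. Since $\Gamma\to\Gamma_\C$ is a homotopy equivalence, its base change to $\D$ is $\Loc(\Gamma)$. The functor $Z_{h\Gamma}=\Q\otimes_{w\Gamma_\C}Z$ lifts the usual homotopy orbits.

The algebra $w\Gamma_\C$ is connective, with $\pi_0=\Q$ in weight zero. So its modules have Postnikov towers, and the layers are sums of objects $\Sigma^m\Q\tw n$ with trivial action.

The group $\Gamma_\C$ acts naturally on $X^K$, so $\Phi^K$ lifts to a symmetric monoidal functor $\mathscr N_G\to\Loc^\gr(\Gamma)$. The image of $\bS^V$ has a single Postnikov layer $\Sigma^n\Q\tw n$, so it is invertible. We therefore obtain
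\[\Phi^K\colon\Sp_G^\gr\to\Loc^\gr(\Gamma).\]
Its base change to $\D$ is a symmetric monoidal left adjoint extending the fixed points of $G$-spaces. By the universal property of $\Sp_G$, it is the usual geometric fixed point functor.

For $X\in\Sp^\gr_G$ we abbreviate $h(\upsilon X)$ to $hX$. Taking $\Gamma=W^e_GK$, we find that
\[(hX)_K=\pi_*\tot\big((\Phi^KX)_{h\Gamma}\big)\]
has a natural grading by weight. Suspension preserves the weights, and the twist $\tw n$ raises them by $n$. The map $\kappa$ preserves weights because it is induced by a homomorphism of algebraic groups. The maps $c_g$ preserve weights because they are induced by the natural isomorphisms of varieties $g\colon X^K\to X^{gKg^{-1}}$, which are compatible with products and with the actions of the Weyl groups. Thus the decomposition of $hX$ by weight takes place in $\V(G)$.

\begin{defn}
An object $X\in\Sp^\gr_G$ is \emph{pointwise pure} if the underlying object of $\Phi^KX$ in $\Dg$ is pure for every $K\le G$.
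\end{defn}

The objects $\bS^V$ and their inverses $\bS^{-V}$ are pointwise pure. Pointwise purity is preserved by tensor products and by restriction.

\begin{prop}\label{prop:pure}
If $X$ is pointwise pure, or if $X=O_H$, then $hX$ is pure.
\end{prop}
\begin{proof}
We first show that $H_*B\Gamma=\pi_*\Q_{h\Gamma}$ is pure for connected $\Gamma$; compare~\cite[III, 9.1.1]{De}. If $\Gamma$ is a torus, then $\pi_*w\Gamma_\C$ is an exterior algebra $\Lambda$ on classes of degree $1$ and weight $2$. So $\mathrm{Tor}^\Lambda(\Q,\Q)$ is a divided power algebra on classes of total degree $2$ and weight $2$, and the bar spectral sequence shows that $\Q_{h\Gamma}$ is pure. In general $H_*B\Gamma$ is a quotient of $H_*BS$, where $S$ is a maximal torus.

Now let $Z\in\Loc^\gr(\Gamma)$ have pure underlying object. Its Postnikov layers are sums of objects $\Sigma^n\Q\tw n$, so their homotopy orbits are pure. Pure objects are closed under extensions and filtered colimits, so $(\tau_{\le n}Z)_{h\Gamma}$ is pure for every $n$. It agrees with $Z_{h\Gamma}$ in degrees at most $n$. This proves the first case.

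For the second, Lemma~\ref{lem:induction} shows that $h^G(G/H_+)$ is spanned by the conjugates of the image of
\[h^H(S^0)\to h^H(i^*G/H_+)\xrightarrow{\ \kappa\ }h^G(G/H_+)|_H.\]
The source is pure by the first case. The first map preserves weights since it is induced by the map of $H_\C$-varieties $*\to O_H$.
\end{proof}

\section{Formality}
In this section we show that the dg category $\cI_G$ is formal, and deduce the main results.

\subsection{Lifting the injective spectra}
\begin{prop}\label{prop:lift}
For each $G$-system $P$ there is an object $\bI P\in\Sp^\gr_G$ and an equivalence $\upsilon\bI P\simeq IP$ with the following properties.
\begin{enumerate}
\item If $hX$ is pure, then $\gmap(X,\bI P)$ is pure and $\tot\gmap(X,\bI P)\to\map(\upsilon X,IP)$ is an equivalence. In particular, every map $\upsilon X\to IP$ lifts to a map $X\to\bI P$.
\item The object $\bI P$ is pointwise pure.
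\end{enumerate}
\end{prop}
\begin{proof}
Let $h^{\mathrm p}X$ be the natural summand of $hX$ on which weight equals degree. The functor sending $X$ to the degree zero maps $h^{\mathrm p}X\to P$ is cohomological and takes sums to products. By Lemma~\ref{lem:degrading} and Brown representability, it is represented by an object $\bI P$. The universal element gives a map $h\bI P\to h^{\mathrm p}\bI P\to P$, and hence a map $c\colon\upsilon\bI P\to IP$.

Suppose that $hX$ is pure. Then $h^{\mathrm p}(\Sigma^mX\tw n)$ is $\Sigma^mhX$ if $m=n$, and is zero otherwise. So $[\Sigma^mX\tw n,\bI P]$ vanishes for $m\neq n$, and for $m=n$ the map $f\mapsto c\circ\upsilon f$ identifies it with $[\Sigma^m\upsilon X,IP]$. In other words, $\gmap(X,\bI P)$ is pure and the composite
\[\tot\gmap(X,\bI P)\to\map(\upsilon X,\upsilon\bI P)\xrightarrow{\ c\ }\map(\upsilon X,IP)\]
is an equivalence. By Proposition~\ref{prop:pure} we may take $X=O_K$. In this case the first map is an equivalence by Lemma~\ref{lem:degrading}. So $c$ is an equivalence, and (1) follows.

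For (2), fix $K\le G$ and let $i\colon K\to G$ be the inclusion. Since $\kappa$ preserves weights, it induces a map $i^*\bI_GP\to\bI_K(P|_K)$ lifting the equivalence of Lemma~\ref{lem:induction}. This map is an equivalence because $\upsilon$ is conservative. To show that $\Phi^K\bI P$ is pure, we may therefore assume that $K=G$.

Let $z\in\pi_m\Phi^GIP$. By the colimit formula for geometric fixed points, $z$ lies in the image of $\Phi^Gf$ for some map $f\colon\Sigma^mS^{-V}\to IP$ with $V^G=0$. The object $X=\Sigma^m\bS^{-V}\tw m$ is pointwise pure. By Proposition~\ref{prop:pure} and (1), the map $f$ lifts to a map $X\to\bI P$. Since $\Phi^GX\simeq\Sigma^m\Q\tw m$, the class $z$ has weight $m$.
\end{proof}

\subsection{The formality theorem}
We use enriched $\infty$-categories in the sense of~\cite{GH}. A presentable module over $\Dg$ or $\D$ is enriched over that category, functorially in linear functors~\cite{GH,He}. A monoidal functor $\phi$ between the bases induces a change of enrichment $\phi_*$. Categories enriched over $\D$ are the same as dg categories up to quasi-equivalence~\cite{Hau}. In particular $\Sp_G$ is a pretriangulated dg category.

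\begin{thm}\label{thm:formal}
There is an equivalence of dg categories $\cI_G\simeq\Cof(G)$ which induces $h$ on graded homotopy categories. It is natural in injective homomorphisms, acting by $i^*$ and $\Res$, and it carries $S^U\wedge-$ to $\Sigma^U$.
\end{thm}
\begin{proof}
Let $\cI^\gr_G\subseteq\Sp^\gr_G$ be the full $\Dg$-enriched subcategory of pointwise pure objects $Y$ with $\upsilon Y\in\cI_G$. It contains every $\bI P$ by Proposition~\ref{prop:lift}(2). Conversely, if $Y\in\cI_G^\gr$ then $hY$ is pure. So an equivalence $\upsilon Y\simeq IP$ lifts to a map $Y\to\bI P$, which is an equivalence as $\upsilon$ is conservative. Proposition~\ref{prop:lift}(1) now shows that all mapping objects of $\cI_G^\gr$ are pure, and that $\upsilon$ induces an equivalence
\[\tot_*\cI_G^\gr\simeq\cI_G.\]

Let $p$ be the functor from the ordinary category of graded vector spaces to $\Dg$ which places degree $n$ in weight $n$. It is symmetric monoidal. It is also fully faithful: the mapping space from $\Sigma^m\Q\tw m$ to $\Sigma^n\Q\tw n$ is contractible if $m\ne n$, and is the discrete space $\Q$ if $m=n$. Its essential image consists of the pure objects.

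It follows that $p_*$ is an equivalence from graded linear categories to $\Dg$-enriched categories with pure mapping objects. The inverse takes the homology of the mapping objects. Therefore
\[\cI_G\simeq\tot_*\cI_G^\gr\simeq\tot_*p_*(\pi_*\cI_G).\]
The composite $\tot\circ p$ regards a graded vector space as a complex with zero differential. By Corollary~\ref{cor:injectives}(1), the right hand side is the dg category $\Cof(G)$.

Each of these equivalences is natural for $\Dg$-linear left adjoints which preserve the subcategories $\cI^\gr$. The restriction functors and the functors $\bS^U\otimes-$ are of this kind, by Lemma~\ref{lem:induction} and because they preserve pointwise purity. By Corollary~\ref{cor:injectives}(1), the functors they induce on the categories $\Cof(G)$ are $\Res$ and $\Sigma^U$. The identification with $\Res$ respects composition of homomorphisms because $\kappa$ does.
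\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound on the injective dimension is Theorem~\ref{thm:dimension}. By Corollary~\ref{cor:injectives}(2), $\Sp_G$ is the pretriangulated hull of $\cI_G$. By Proposition~\ref{prop:derived}, $\D\A(G)$ is the pretriangulated hull of $\Cof(G)$. So Theorem~\ref{thm:formal} gives equivalences $\Theta_G$ which are natural in $G$, and which carry $i^*$ to $\R\!\Res$ and $S^U\wedge-$ to $\Sigma^U$. Passing to left adjoints shows that $i_*$ corresponds to $\Ind$. By the Wirthm\"uller equivalence, $i_!$ corresponds to $\Ind\Sigma^{-\tau}$.

Finally, we have isomorphisms
\[\Hom(H_*\Theta_GX,TP)\cong[\Theta_GX,\Theta_GIP]_*\cong[X,IP]^G_*\cong\Hom(hX,TP),\]
natural in $X$ and in $TP\in\Cof(G)$. Every object of $\A(G)$ is the kernel of a map between the injective objects $TP$, so $M\mapsto\Hom(M,-)|_{\Cof(G)}$ is fully faithful. Hence $H_*\Theta_GX\cong hX$.
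\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
By Lemma~\ref{lem:modules}(3) we have $(TP)_1=H_*BG_e\otimes P_1$. The inverse of that isomorphism is $x\otimes f\mapsto\sum x'\otimes f(x'')$, where $\sum x'\otimes x''$ is the coproduct of $x$. So at the trivial subgroup $\delta$ is given by the coproduct. The objects of $\A(G)$ concentrated at the trivial subgroup are therefore the $\pi_0G$-equivariant $H_*BG_e$-comodules, that is, the objects of $\Tors(G)$.

The inclusion $\Tors(G)\to\A(G)$ is exact and fully faithful, and it has the exact right adjoint $M\mapsto M_1$. So it identifies $\D\Tors(G)$ with the objects of $\D\A(G)$ whose homology is concentrated at the trivial subgroup. By Lemma~\ref{lem:conservative}, these correspond under $\Theta_G$ to the free $G$-spectra.

We use the equivalences $\Sigma^{\mathfrak g}\Theta_G$. For $N\in\Tors(H)$ we have $\Ind N=\Q[\pi_0G]\otimes_{\Q[\pi_0H]}\theta^*N$ and $\Sigma^{\mathfrak g}\Ind\Sigma^{-\mathfrak h}N\cong\Ind\Sigma^\tau N$. So Theorem~\ref{thm:main} gives the formulas for $i_*$ and $i_!$. The formula for $i^*$ follows by taking the right adjoint of the first.

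The functor $F(EG_+,-)$ is an equivalence from free to cofree $G$-spectra. It commutes with $i^*$, and hence with both adjoints of $i^*$. This gives the cofree case.
\end{proof}

\appendix
\section{Quillen functors}\label{sec:appendix}
Here we translate Theorem~\ref{thm:main} into the language of model categories. We write $\Sp_G^{\mathscr O}$ for orthogonal $G$-spectra with the rational stable model structure~\cite{MM}.

\begin{lem}
The category $d\A(G)$ has a combinatorial model structure whose cofibrations are the monomorphisms and whose weak equivalences are the quasi-isomorphisms. Its underlying $\infty$-category is $\D\A(G)$, and $(\Ind,\Res)$ is a Quillen pair.
\end{lem}
\begin{proof}
The functor $T$ is built from small limits and colimits, so it is accessible. Hence $\A(G)$ and $d\A(G)$ are accessible~\cite[\S2.H]{AR}. Their colimits and finite limits are calculated in $\V(G)$, so they are Grothendieck categories.

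We check the hypotheses of Smith's theorem~\cite[Theorem 1.7]{Be}. The monomorphisms are generated by a set~\cite[Proposition 1.12]{Be}. The quasi-isomorphisms form an accessible class which is closed under retracts and satisfies two out of three. The injective quasi-isomorphisms are closed under pushouts and transfinite composition. Finally, a map with the right lifting property against all monomorphisms is a split epimorphism whose kernel is injective in $d\A(G)$. The kernel is a retract of its own cone, so the map is a quasi-isomorphism.

The dg nerve of $d\A(G)$ is its localization at the chain homotopy equivalences, by the proof of~\cite[Proposition 1.3.4.5]{HA}. This identifies the underlying $\infty$-category. The left adjoint $\Ind$ is exact, so it is left Quillen.
\end{proof}

\begin{prop}
For every compact Lie group $G$ there are left Quillen equivalences $\Sp_G^{\mathscr O}\leftarrow\mathscr U_G\to d\A(G)$ which realize $\Theta_G$. For every inclusion $i\colon H\to G$ there is a diagram of left Quillen functors
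\[
\begin{tikzcd}
\Sp_G^{\mathscr O} & \mathscr U_G \arrow[l] \arrow[r] & d\A(G)\\
\Sp_H^{\mathscr O} \arrow[u,"i_*"] & \mathscr U_H \arrow[l] \arrow[r] \arrow[u] & d\A(H) \arrow[u,"\Ind"']
\end{tikzcd}
\]
in which each square commutes up to a zig-zag of natural weak equivalences on cofibrant objects.
\end{prop}
\begin{proof}
By~\cite{Du2} there is a left Quillen equivalence $\mathscr U_G\to d\A(G)$, where $\mathscr U_G$ is a left Bousfield localization of the projective model category $U(C)$ of simplicial presheaves on a small category $C$.

Let $\mathscr M$ be any of the model categories in the statement, and write $\mathscr M_\infty$ for its underlying $\infty$-category. Every functor $C\to\mathscr M_\infty$ is represented by a strict diagram $C\to\mathscr M$, uniquely up to a zig-zag of weak equivalences~\cite[Theorem 7.9.8]{Ci}. Up to weak equivalence, such a diagram extends to a left Quillen functor $U(C)\to\mathscr M$, again uniquely up to a zig-zag~\cite[Proposition 2.3]{Du1}. This functor descends to $\mathscr U_G$ exactly when its derived functor inverts the localizing maps. So every left adjoint $(\mathscr U_G)_\infty\to\mathscr M_\infty$ is realized by a left Quillen functor, uniquely up to a zig-zag of natural weak equivalences on cofibrant objects.

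Applying existence to $\Theta_G^{-1}$, $\Theta_H^{-1}$ and $\Ind$ gives the left hand horizontal functors and the middle vertical functor. Both squares commute on underlying $\infty$-categories by Theorem~\ref{thm:main}, so uniqueness completes the proof.
\end{proof}

\end{document}
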